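\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{The generic polygonal billiard is topologically mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
For every $n\geq3$ we prove that the billiard flow is topologically mixing in a dense $G_\delta$ set of $n$-gons, and that mixing at any fixed resolution holds on an open dense set of $n$-gons.
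\end{abstract}

\section{Introduction}
This paper shows that the billiard flow in a generic polygon is topologically mixing on its whole three-dimensional phase space. Chaika and Forni \cite[Section 1.2]{CFo} asked whether there is even one such polygon. The proof combines approximation by rational polygons with two ways of producing orbits of every large length that survive a perturbation of the table. We begin with the results and terminology. Section \ref{unfold} recalls the unfolding construction, and Section \ref{generic} gives four conditions that hold for a generic polygon. Sections \ref{with} and \ref{without} treat polygons with and without a stable periodic orbit, and Section \ref{end} combines the two cases.

\begin{defn} Let $\cP_n$ be the space of simple polygons $P\subset\mathbb C$ with $n$ sides, labelled counterclockwise, no two consecutive sides being parallel. The billiard flow $\phi_t$ acts on $P\times S^1$ and is defined until a vertex is hit. For open sets $U,V$ put
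$$N(U,V)=\{t>0:\phi_t(U)\cap V\neq\emptyset\}.$$
The flow is \emph{topologically mixing} if $N(U,V)$ contains a half-line whenever $U$ and $V$ are nonempty.
\end{defn}

\begin{thm}\label{main} For every $n\geq3$, the billiard flow is topologically mixing for all polygons in a dense $G_\delta$ subset of $\cP_n$.
\end{thm}

\begin{rem} The generic polygon is known to be topologically transitive \cite{ZK}, ergodic \cite{KMS} and weakly mixing \cite{CFo}, and its billiard map is topologically weakly mixing \cite{BT}. The recent preprints \cite{O1,O2} give ergodicity and weak mixing for all irrational triangles. These properties allow an unbounded set of exceptional times, and we use none of these results.
\end{rem}

\begin{rem} Chaika \cite{C} constructed a topologically mixing interval exchange transformation. Chaika and Fickenscher \cite{CFi} found a residual set of them, and deduced topological mixing in a fixed direction in some L-shaped tables. We borrow two ideas from these papers: long repetitions of two blocks with arithmetically independent lengths, and pairs of orbits with a common past.
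\end{rem}

Approximation by rational polygons controls only bounded times, and no rational polygon is topologically mixing. Theorem \ref{main} comes from the following stability result.

\begin{thm}\label{open} Let $n\geq3$ and $\epsilon>0$. There is an open dense set of $P\in\cP_n$ with the following property: for some $T$, the set $\phi_t(B)$ is $\epsilon$-dense in $P\times S^1$ for every ball $B$ of radius $\epsilon$ and every $t>T$.
\end{thm}

\begin{rem} We do not treat Lebesgue almost every polygon, nor measure theoretic mixing. A preprint of Forni \cite{Fo} asserts that every polygon has a periodic orbit. This would make Section \ref{without} unnecessary, but we do not rely on it.
\end{rem}

\begin{defn} The \emph{double} $M$ of $P$ is the flat sphere obtained by gluing $P$ to its mirror image $\bar P$ in side $n$, along all corresponding sides. We call $P$ and $\bar P$ \emph{faces}. An \emph{orbit} is a geodesic of $M$ that misses the vertices. A \emph{box} is the product of an open disc, whose closure is interior to a face, and an open arc of directions, both with rational data.
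\end{defn}
The billiard flow is a quotient of the geodesic flow of $M$. From now on $\phi_t$ and $N(U,V)$ refer to the latter. A box of $P$ is also a box of all nearby polygons.

\begin{defn} Let side $j$ lie on the line $\operatorname{Re}(z\bar\nu_j)=p_j$, where $\nu_j$ is its outer unit normal. For $j<n$ put $\beta_j=2(\arg\nu_j-\arg\nu_n)$. The \emph{level} $m(t)\in\Z^{n-1}$ of an orbit has as $j^{th}$ entry the number of crossings of side $j$ from $\bar P$ to $P$ up to time $t$, minus the number from $P$ to $\bar P$.
\end{defn}
The quantities $\beta,\arg\nu_n,p$ are local coordinates on $\cP_n$, and $P$ is \emph{rational} if $\beta\in2\pi\Q^{n-1}$. The direction of an orbit satisfies
\begin{equation}\label{dir}\theta(t)=\theta(0)+\langle m(t),\beta\rangle \pmod{2\pi}.\end{equation}

\begin{defn} A \emph{generalized orbit} is a path $\R\to M$ that is geodesic off the vertices, together with a choice of left or right at each passage through a vertex. There it continues as the limit of parallel geodesics passing on the chosen side. Its level and direction are read from a nearby path passing on these sides. It \emph{enters $O$ at all phases mod $h$} if the positive times at which it is in $O$ project onto $\R/h\Z$.
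\end{defn}

\section{The unfolding construction}\label{unfold}
See \cite{MT} for background. Let $S_j(z)=-\nu_j^2\bar z$, and let $\Lambda\subset S^1$ be the group generated by the $e^{i\beta_j}$. The \emph{unfolding} $X$ has a face $gP$ for each $g$ in the group generated by the $S_j$, with side $j$ of $gP$ glued to side $j$ of $gS_jP$. It is a translation surface whose marked points are the vertices, and it covers $M$ with group $\Lambda$. If $P$ is rational then $X$ is compact. Its flow in direction $\theta$ is then a copy of $\phi_t$ on the \emph{invariant surface} of vectors with direction in $\theta+\arg\Lambda$.

The level defines a $\Z^{n-1}$-cover $\widetilde X$ of $M$ minus the vertices. It is also a translation surface, and equals $X$ when $\beta_1,\dots,\beta_{n-1},2\pi$ are rationally independent. A closed orbit whose level after one period is $m_0$ persists under small perturbations that keep $\langle m_0,\beta\rangle$ fixed. It is \emph{stable} if $m_0=0$, that is, if it closes in $\widetilde X$ \cite{GSV}. Let $\cS\subset\cP_n$ be the open set of polygons with a stable periodic orbit.

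We will use the following standard facts.
\begin{enumerate}
\item[(F1)] If $P_k\to P$, any sequence of generalized orbits of the $P_k$, or of orbit segments defined on intervals exhausting $\R$, has a subsequence converging to a generalized orbit of $P$. Convergence is locally uniform and respects the choices of sides. The level changes by a bounded amount in unit time, locally uniformly in $P$.
\item[(F2)] The saddle connections in one direction cut a compact translation surface into finitely many \emph{components}. Each is a cylinder or is \emph{minimal}, meaning that its infinite half-orbits are dense in it. Let $Y_W$ be the closure of the set of orbits of a component $W$ among generalized orbits. If $W$ is minimal then $Y_W$ is a minimal flow. Each side of a saddle connection determines a \emph{one-sided orbit}, which runs along it and passes every vertex on that side. It lies in $Y_W$ for the component $W$ on that side. All but countably many directions have no saddle connection.
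\item[(F3)] A closed connected translation surface of area $A$ has a cylinder of width at least $c\sqrt A$ with no marked point inside. Here $c>0$ depends only on the total angle at the singular and marked points \cite[Theorem 1.3]{Vo}; see also \cite{Sm}.
\item[(F4)] A compact translation surface with polygonal boundary embeds in a closed one: glue it to its image under rotation by $\pi$, and mark the corners. We call this \emph{doubling}.
\end{enumerate}
By a component of $\widetilde X$ we mean a cylinder or minimal component lying in finitely many faces. By (F2) and (F4), a one-sided orbit whose level is bounded in the future or in the past lies in $Y_W$ for such a component $W$.

\begin{lem}\label{close}
(a) A minimal component $W$ contains cylinders whose directions converge to that of $W$ without being equal to it. If the flow in $W$ enters a box, so do the boundaries of all but finitely many of these cylinders.

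(b) Let $P_k\to P$. Suppose that $P_k$ has an orbit segment of length $k$ on which the level is bounded independently of $k$. Then $P_k\in\cS$ for large $k$.
\end{lem}
\begin{proof} (a) Take the direction of $W$ vertical, double $W$ if it has boundary, and apply $\operatorname{diag}(e^t,e^{-t})$. By (F3) there is a cylinder of definite width, hence of bounded circumference. For large $t$ the boundary saddle connections are too short to cross it, so it gives a cylinder in $W$. In the original metric its horizontal holonomy is nonzero and $O(e^{-t})$. Only finitely many cylinders have bounded length, so the directions converge to the vertical. The boundaries then follow elements of $Y_W$ for longer and longer times, and $Y_W$ is minimal.

(b) The segment lifts to a union $Z$ of a fixed number of faces of $\widetilde X(P_k)$, each of diameter at most $d$. Take it to be vertical. If an infinite vertical half-orbit stays in $Z$, it is closed or dense in a minimal component, and we are done by (a). Otherwise the vertical lines through the vertices cut $Z$ into a bounded number of trapezoids with top and bottom on $\partial Z$. The height of each varies by at most $2d$.

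Fix a large $A$. For large $k$ one trapezoid is very tall. So there is $H\geq d$ such that no trapezoid has least height in $(H,AH)$ and some have least height at least $AH$. Let $S$ be the union of the latter and $w$ their total width. Then $S$ has area at least $AHw$. Its boundary consists of a bounded number of segments, of horizontal extent at most $w$ and vertical extent at most $3H$. After an area preserving diagonal map these have length at most $\sqrt{6Hw}$. If $A$ is large enough, (F3) gives a wider cylinder in the double of the largest connected piece of $S$. It cannot meet the boundary, so $Z$ contains a closed orbit.
\end{proof}

Write $\hol\gamma\in\mathbb C$ for the holonomy of a cycle, $\gamma\cdot\delta$ for the intersection number, and $z\wedge z'=\operatorname{Im}(\bar zz')$. The next lemma is a form of Schwartzman's relation between eigenvalues and asymptotic cycles \cite{Sch}.

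\begin{lem}\label{eigen} Let $W$ be a minimal component with unit direction vector $u$. Let $a_i,b_i$ $(1\leq i\leq g)$ be cycles in $W$ forming a symplectic basis of its homology modulo boundary loops. Then $g\geq1$. If the product flow on $Y_W\times\R/h\Z$ is not minimal, there are an integer $k\neq0$ and an integer cycle $\delta$ in $W$ with
$$k\sum_i\hol a_i\wedge\hol b_i=\hol\delta\wedge hu.$$
\end{lem}
\begin{proof} Take $u$ vertical and write $\hol=x+iy$. The class $x$ vanishes on boundary loops but not on first return loops to a horizontal segment. Hence $g\geq1$.

A proper minimal subset of the product has a finite stabilizer in $\R/h\Z$. It therefore defines a continuous $F:Y_W\to\R/\Z$ with $F\circ\phi_t=F+kt/h$, where $k\neq0$. Two elements of $Y_W$ that agree on a half-line have the same value of $F$. Since $W$ contains no vertical saddle connection, $F$ descends to a continuous function on the metric completion of $W$, a compact surface with vertical boundary. Let $[F]$ be its integer cohomology class and put $v=(k/h)y-[F]$. Then $v$ vanishes on boundary loops.

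Let $T$ be the first return map to a horizontal segment $I\subset W$, with intervals $I_\alpha$ and return loops $\gamma_\alpha$. Let $f$ be a real lift of $F|_I$. On $I_\alpha$ we have $f\circ T-f=v(\gamma_\alpha)$. Integrating over $I$ shows that $v$ vanishes on $\sum|I_\alpha|\gamma_\alpha$, which is Poincar\'e dual to $x$. Thus $\sum_i(x(a_i)v(b_i)-x(b_i)v(a_i))=0$. This is the required identity, with $\delta=\sum_i([F](b_i)a_i-[F](a_i)b_i)$.
\end{proof}

\begin{cor}\label{phases} Let $P$ be rational and $h>0$. In all but countably many directions, every generalized orbit on $X$ enters every nonempty open subset of $X$ at all phases mod $h$.
\end{cor}
\begin{proof} In a direction without saddle connections there is one component, and the left side in Lemma \ref{eigen} is $k\operatorname{Area}(X)\neq0$. For given $k$ and $\delta$ the equation has at most two solutions $u$.
\end{proof}

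\section{The generic polygon satisfies four conditions}\label{generic}
A \emph{$c$-chain} is a sequence $m_0,\dots,m_k\in\Z^{n-1}$ with $|m_{i+1}-m_i|\leq c$. Given a box $O$, a direction is \emph{trapped} if it is the initial direction of a generalized orbit that does not enter $O$ at any positive time. A \emph{fork} is a geodesic ray ending at a vertex, together with its left and right continuations, called its \emph{branches}. It \emph{passes through} $O_1\times O_2$ if at some positive time, before either has met another vertex, one branch is in $O_1$ and the other is in $O_2$.

The conditions on $P$ are:
\begin{enumerate}
\item The numbers $\nu_1,\dots,\nu_n,p_1,\dots,p_n$ are algebraically independent.
\item For every box and every $c$ there is $R$ such that $|m_k-m_0|\leq R$ whenever $(m_i)$ is a $c$-chain and, for some $\theta$, all the directions $\theta+\langle m_i,\beta\rangle$ are trapped.
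\item For all nonempty open $U,V$, the set $N(U,V)$ contains arbitrarily long intervals.
\item For all boxes $O_1,O_2$, some fork passes through $O_1\times O_2$.
\end{enumerate}
By \eqref{dir}, condition 2 implies that a generalized orbit whose level is unbounded in the future is dense in the future. Reversing time gives the same for the past.

\begin{prop}\label{residual} A residual set of polygons satisfies conditions 1--4.
\end{prop}

Condition 2 will come from the next lemma. Near a rational polygon the direction drifts slowly, so it cannot jump over a minimal direction.

\begin{lem}\label{barrier} Let $Q$ be rational, let $O$ be a box meeting all its invariant surfaces, and let $h,c>0$. The following holds for all $(P,h')$ close enough to $(Q,h)$. Let $(m_i)$ be a $c$-chain and $\theta$ a direction. Suppose that each $\theta+\langle m_i,\beta(P)\rangle$ is the initial direction of a generalized orbit of $P$ that misses $O$ at some phase mod $h'$. Then
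$$|\langle m_k-m_0,\beta(P)-\beta(Q)\rangle|\leq2\pi.$$
\end{lem}
\begin{proof} Let $q=|\Lambda(Q)|$ and choose a direction $\theta^*$ as in Corollary \ref{phases}. By (F1) there is $\eta>0$ such that, for $(P,h')$ near $(Q,h)$, every generalized orbit with initial direction within $\eta$ of $\theta^*+\frac{2\pi}q\Z$ enters $O$ at all phases mod $h'$. Since $\langle m_i,\beta(Q)\rangle\in\frac{2\pi}q\Z$, the real numbers $\theta+\langle m_i,\beta(P)-\beta(Q)\rangle$ avoid this periodic family of intervals. When $c|\beta(P)-\beta(Q)|<\eta$ their steps are too small to cross one.
\end{proof}

Conditions 3 and 4 need some arithmetic. Call $P$ \emph{free} if it satisfies condition 1, or if $|\Lambda|$ is a prime at least $5$ and the $p_j$ are algebraically independent over $\Q(\nu_1,\dots,\nu_n)$. Free rational polygons with arbitrarily large $|\Lambda|$ are dense. For these, $X\to M$ is fully branched over every vertex, so $X$ has genus $(n-2)(|\Lambda|-1)/2\geq2$.

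\begin{lem}\label{periods} Let $P$ be free, and let $\gamma^i,\delta^i$ be finitely many rational cycles in $X$ minus the vertices. If $\sum_i\hol\gamma^i\wedge\hol\delta^i=0$ then $\sum_i\gamma^i\cdot\delta^i=0$. Under condition 1, a cycle with zero holonomy is null-homologous in $X$ minus the vertices.
\end{lem}
\begin{proof} For $\lambda\in\Lambda$ let $\gamma_{j,\lambda}$ be the signed number of times that $\gamma$ leaves the face $\lambda P$ through side $j$. Reflection in side $j$ is $z\mapsto S_jz+2p_j\nu_j$, so
$$\hol\gamma=2\sum_{j,\lambda}\gamma_{j,\lambda}\,p_j\nu_j\lambda .$$
In a rational relation $\sum b_\lambda\lambda=0$ the coefficients are all equal, and they are zero under condition 1. Thus under condition 1, $\hol\gamma=0$ forces all $\gamma_{j,\lambda}=0$. This is the last claim, since $X$ minus the vertices retracts to the graph dual to the faces.

For the first claim fix $j<l$ and put
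$$b^{jl}_\lambda=\sum_i\sum_{\mu\in\Lambda}\big(\gamma^i_{j,\mu}\delta^i_{l,\mu\lambda}-\delta^i_{j,\mu}\gamma^i_{l,\mu\lambda}\big),\qquad B=\sum_\lambda b^{jl}_\lambda\lambda .$$
The coefficient of $p_jp_l$ in $\sum_i\hol\gamma^i\wedge\hol\delta^i$ is $4\operatorname{Im}(\bar\nu_j\nu_lB)$, and it must vanish. Hence $B=\kappa\bar B$, where $\kappa=\kappa_{jl}=\nu_j^2\bar\nu_l^2$ is the rotation $S_jS_l$. So $b^{jl}_\lambda-b^{jl}_{\kappa/\lambda}$ does not depend on $\lambda$. It changes sign under $\lambda\mapsto\kappa/\lambda$, so it is zero. In particular $b^{jl}_1=b^{jl}_\kappa$.

The intersection number $\gamma\cdot\delta$ is the sum over all faces of $\frac12\sum_{j<l}(\gamma_j\delta_l-\delta_j\gamma_l)$, where $\gamma_j,\delta_j$ count exits through the sides in counterclockwise order. The faces $\mu P$ with $\mu\in\Lambda$ contribute $\frac12\sum_{j<l}b^{jl}_1$ to $\sum_i\gamma^i\cdot\delta^i$. Any other face $gP$ has its sides in the reverse order. Its neighbors across sides $j$ and $l$ are $\mu P$ and $\mu\kappa_{jl}P$, with $\mu=gS_j$. These faces therefore contribute $-\frac12\sum_{j<l}b^{jl}_{\kappa_{jl}}$, and the total is zero.
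\end{proof}

\begin{lem}\label{disjoint} Let $P$ be free. If $C$ is a cylinder of circumference $h$ in $X$ and $W$ is a parallel minimal component, then $Y_W\times\R/h\Z$ is minimal.
\end{lem}
\begin{proof} Otherwise Lemma \ref{eigen} gives $k\sum\hol a_i\wedge\hol b_i=\hol\delta\wedge\hol C$. By Lemma \ref{periods}, $kg=\delta\cdot C$. But $kg\neq0$, while $\delta$ is disjoint from $C$.
\end{proof}

\begin{lem}\label{prongs} Let $P$ be free and rational, and suppose that $X$ has a vertical cylinder. Then some vertex has two upward rays, at angle $2\pi$, with the following property. The components on their right, or those on their left, are a cylinder of some circumference $h$ and a component that is either minimal or a cylinder of circumference not in $h\Q$.
\end{lem}
\begin{proof} Suppose not. Then if one upward ray at a vertex has a cylinder on its right, all upward rays there do, with commensurable circumferences. The same holds on the left.

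Let $C$ be a vertical cylinder and let $\Gamma$ be the connected component of its left boundary in the graph of vertical saddle connections. Let $\Gamma_0$ be the set of vertices of $\Gamma$ whose upward rays have cylinders commensurable with $C$ on their right. Every upward ray from $\Gamma_0$ is a saddle connection ending in $\Gamma_0$. These account for all downward rays at $\Gamma_0$, because each vertex has as many downward rays as upward ones. So $\Gamma_0$ contains all vertices of $\Gamma$, and all vertical rays from them lie in $\Gamma$. Hence the components on the left of $\Gamma$ are cylinders too. They are commensurable with each other, and their circumferences add up to the length of $\Gamma$, as do those on the right. So they are commensurable with $C$. The same argument applies to the right boundary of $C$.

By connectedness, $X$ is a union of cylinders $C_i$ with $\hol C_i=q_i\hol C$, $q_i\in\Q$. Lemma \ref{periods} gives $C_i\cdot\delta=q_i\,C\cdot\delta$ for every cycle $\delta$. If $w_i$ is the width of $C_i$, it follows that
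$$|\hol\delta\wedge\hol C|=|\hol C|\,\Big|\sum_i w_i\,C_i\cdot\delta\Big|=|C\cdot\delta|\operatorname{Area}(X).$$
Choose $\delta$ with $C\cdot\delta\neq0$, and write $\operatorname{Area}(X)=\sum\hol a_i\wedge\hol b_i$ using a symplectic basis. Lemma \ref{periods} now shows that $X$ has genus $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{residual}] Condition 1 fails only on countably many proper analytic subsets.

For condition 2, fix a box $O$, an integer $c$ and an open set of polygons. Choose in it rational polygons $Q_1,\dots,Q_{n-1}$ with affinely independent $\beta(Q_i)$. Take each $|\Lambda(Q_i)|$ so large that $O$ meets all invariant surfaces, and take each $Q_i$ in the neighborhoods that Lemma \ref{barrier} gives for its predecessors, with $h=1$. Let $P$ lie in all these neighborhoods, with $\beta(P)$ off the affine span of the $\beta(Q_i)$. The vectors $\beta(P)-\beta(Q_i)$ form a basis, so Lemma \ref{barrier} bounds $|m_k-m_0|$. Thus the condition for $O$ and $c$ holds on an open dense set.

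For conditions 3 and 4, fix boxes $O_1,\dots,O_4$. Take a free rational polygon with $|\Lambda|$ large, and a direction without saddle connections. By (F1) and (F2), in all nearby directions every generalized orbit enters each $O_i$. By Lemma \ref{close}(a) one of these directions has a cylinder. Take two rays as in Lemma \ref{prongs}, say with the components on their right, and extend them to right one-sided orbits $\xi_1,\xi_2$. Then $\xi_1$ has period $h$. Also $\xi_2$ enters each $O_i$ at all phases mod $h$, by Lemma \ref{disjoint} or by incommensurability. So $(\xi_1,\xi_2)$ visits $O_1\times O_2$ and later $O_3\times O_4$. Turn both rays slightly to the right. They become the branches of a fork, and follow $\xi_1,\xi_2$ for a long time without meeting a vertex. Hence a fork passes through $O_1\times O_2$, and $N(O_1,O_3)\cap N(O_2,O_4)\neq\emptyset$. Both properties are open, so for a residual set they hold for all boxes.

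Condition 3 follows by Furstenberg's argument \cite{Fu}. If $t\in N(U_1,U_2)\cap N(V_1,V_2)$, then
$$N(U_1\cap\phi_{-t}U_2,\,V_1\cap\phi_{-t}V_2)\subset N(U_1,V_1)\cap N(U_2,V_2).$$
So any finitely many sets $N(U_i,V_i)$ have a common element. Apply this to the sets $N(U,\phi_{-j\epsilon}V')$, $0\leq j\leq J$, where $V'$ is small and $\phi_sV'\subset V$ for $|s|\leq\epsilon$. This gives an interval of length $J\epsilon$ in $N(U,V)$.
\end{proof}

\section{A stable periodic orbit produces mixing}\label{with}
For a box $O$, let $\cG(O)$ be the interior of the set of polygons for which $O$ is a box and $N(O,O)$ contains a half-line.

\begin{prop}\label{A} If $P\in\cS$ satisfies conditions 1--3, then $P\in\cG(O)$ for every box $O$ of $P$.
\end{prop}

Fix such $P$ and $O$, so that $X=\widetilde X$. Holonomies of saddle connections and their conjugates are rational functions of $\nu$ and $p$. By condition 1, an algebraic relation among them that holds at $P$ holds at all nearby polygons. In particular parallel saddle connections stay parallel. So a cylinder, its boundary, and any bounded piece of a one-sided orbit persist near $P$.

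\begin{lem}\label{thick} Let $h,G>0$.

(a) A generalized orbit that is dense in the future enters $O$ at all phases mod $h$.

(b) There are a box $U$ and numbers $a,t_0$ such that, for all polygons near $P$, if $t\in N(U,U)$ and $t>t_0$ then $[t+a,t+a+G]\subset N(O,O)$.
\end{lem}
\begin{proof} Choose $\epsilon>0$ and a box $O'$ with $\phi_sO'\subset O$ for $|s|\leq2\epsilon$, with room for perturbation.

(a) By condition 3, each $N(U,O')$ meets every class mod $h$. Shrinking an open set finitely many times, we find $U$ and times $t_j\equiv j\epsilon \pmod h$, $0\leq j\leq h/\epsilon$, with $\phi_{t_j}U\subset O'$. A dense orbit passes through $U$.

(b) By condition 3 there is $a$ with $\tau_j=a+j\epsilon\in N(O',O')$ for $0\leq j\leq G/\epsilon$. Shrinking again, we find a box $U$ and times $s_j$ such that $\phi_{s_j}$ and $\phi_{s_j+\tau_j}$ map the closure of $U$ into $O'$. This persists near $P$. An orbit going from $U$ to $U$ in time $t>\max s_j$ is in $O'$ at times $s_j$ and $t+s_j+\tau_j$. So $t+\tau_j\in N(O',O')$ for each $j$.
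\end{proof}

An orbit that crosses a cylinder at a small angle can make any large number of turns there, while its past and future barely change. The next lemma uses one cylinder, and the two after it use several.

\begin{lem}\label{one} If the boundary of some cylinder enters $O$, then $P\in\cG(O)$.
\end{lem}
\begin{proof} Let $\sigma$ be a saddle connection on the boundary of a cylinder $C$, with a tangent vector $z\in O$. We may assume that $C$ lies on only one side of $\sigma$. Indeed, if it lies on both, join each point of $\sigma$ to itself by a segment crossing $C$ with $k$ turns. These segments fill a cylinder bounded by the two saddle connections issuing from the ends of $\sigma$. The two are distinct, since otherwise $X$ would be a torus, and for large $k$ they enter $O$. Replace $C$ by this cylinder.

Let $h$ be the circumference of $C$, and let $\xi$ be the one-sided orbit on the other side of $\sigma$, with $\xi(0)=z$. We claim that $\xi$ enters $O$ at all phases mod $h$. If its level is unbounded in the future, use Lemma \ref{thick}(a). Otherwise $\xi\in Y_W$ for a component $W\neq C$. If $W$ is minimal, use Lemma \ref{disjoint}. If $W$ is a cylinder, it suffices to show that its circumference is not in $h\Q$. If it were, then by Lemma \ref{periods} a nontrivial combination of the two core curves would bound in $X$ minus the vertices. Some region of their complement would then be a compact flat surface without vertices and with geodesic boundary. By Gauss--Bonnet it would be an annulus, forcing $W=C$.

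Consider an orbit that leaves $C$ through the base point of $z$ at time $0$, at a small angle to $\sigma$. Given $k$ and $t>0$ with $\xi(t)\in O$, if the angle is small enough this orbit is in $O$ at times $-kh$ and $t$. So $t+kh\in N(O,O)$ for all $k\geq0$. Finitely many bounded open intervals of such $t$ cover $\R/h\Z$, so $N(O,O)$ contains a half-line. Only a bounded piece of $\xi$ was used, so the same holds near $P$.
\end{proof}

\begin{lem}\label{cluster} Suppose that no boundary of a cylinder enters $O$. Then there is a finite union $\cC$ of parallel cylinders, with nonempty boundary, such that the outer one-sided orbit of every saddle connection in $\partial\cC$ is dense in the past and in the future.
\end{lem}
\begin{proof} By Lemma \ref{close}(a), no minimal component enters $O$. The boundary orbits of a cylinder have the same levels as its core. So the direction of any component is trapped in every face that the component meets.

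The \emph{cluster} of a component is the union of all parallel components that can be reached from it through shared saddle connections. Its faces form a connected set. By condition 2 its levels have diameter at most $R$, with one $R$ for all clusters. Thus a cluster is a finite union of components, and it has boundary because $X$ is not compact. The outer one-sided orbit of a boundary saddle connection lies in no $Y_W$, so its level is unbounded in both time directions. Clusters exist because $P\in\cS$. It remains to find one without minimal components.

Suppose that a cluster $\cC$ contains a minimal component. Take cylinders $C_k$ in that component as in Lemma \ref{close}(a), with clusters $\cC_k$. If $\cC_k\not\subset\cC$, an orbit in $\cC_k$ crosses $\partial\cC$. The angle tends to $0$ with $k$, so on the outer side this orbit follows an outer one-sided orbit for longer and longer. Its level then varies by more than $R$, which is impossible. Hence $\cC_k\subset\cC$ for large $k$.

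If every cluster contained a minimal component, we would get an infinite decreasing sequence of clusters with distinct directions. Their boundaries would give infinitely many pairwise noncrossing saddle connections in finitely many faces. This is impossible, because on a compact translation surface such a family extends to a triangulation.
\end{proof}

\begin{lem}\label{many} If there is a union $\cC$ as in Lemma \ref{cluster}, then $P\in\cG(O)$.
\end{lem}
\begin{proof} Take the cylinders vertical, with circumferences $h_i$ and widths $w_i$. The left and right boundaries of $\cC$ have equal length. The flow in a direction $(1,\rho_0)$ preserves area, so almost every orbit entering $\cC$ leaves it. Fix one that enters through a saddle connection $\sigma^-$ and leaves through $\sigma^+$, and let $D$ be the total width it crosses.

Changing the slope to $\rho_0+r$ changes the vertical displacement across the $i^{th}$ cylinder by $rw_i$. So there is $\eta>0$ with the following property, in $P$ and in all nearby polygons. If each $rw_i/h_i$ is within $\eta$ of an integer, then the orbit with slope $\rho_0+r$ from the same point of $\sigma^-$ crosses the same saddle connections in the same order. It reaches $\sigma^+$ after time $D\sqrt{1+(\rho_0+r)^2}$.

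The set of such $r$ has bounded gaps, uniformly near $P$. To see this, let $L$ be the smallest rational subspace containing the vector $(w_i/h_i)_i$. By condition 1 this vector stays in $L$ for nearby polygons. At $P$ it generates a minimal flow on the torus corresponding to $L$. By compactness, this flow and all flows on that torus with nearby velocity return to the $\eta$-neighborhood of $0$ with uniformly bounded gaps.

As $r\to\infty$, the past of the crossing orbit converges to the outer orbit of $\sigma^-$. Its future converges to the outer orbit of $\sigma^+$, up to a time shift of at most $|\sigma^+|$. Both outer orbits pass through any given box $U$. Hence there is $G$, independent of $U$, such that for all polygons close enough to $P$ the set $N(U,U)$ meets every sufficiently distant interval of length $G$. Now take the box $U$ given by Lemma \ref{thick}(b) for this $G$.
\end{proof}

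Lemmas \ref{one}, \ref{cluster} and \ref{many} prove Proposition \ref{A}.

\section{Forks produce mixing when there is no stable periodic orbit}\label{without}
\begin{prop}\label{B} Let $\cN$ be a nonempty open set of polygons, disjoint from $\cS$, for all of which $O$ is a box. Then $\cN$ meets $\cG(O)$.
\end{prop}

Say that two generalized orbits \emph{meet} if they are in $O$ at the same positive time. We will find two orbits $x_1,x_2$ such that every orbit meets one of them. We then take a fork whose branches follow $x_1$ and $x_2$, and apply this to its distant past.

A \emph{limit orbit} of $P$ is a limit, as in (F1), of orbit segments of polygons $P_k\to P$. By Lemma \ref{close}(b),
\begin{equation}\label{unb}\text{no limit orbit of a polygon in $\cN$ has bounded level in the future.}\end{equation}
Take a polygon in $\cN$ satisfying condition 2, and a box $O'$ with closure in $O$. All limit orbits of this polygon enter $O'$. By (F1) we may shrink $\cN$ so that, for some $L_0$, every orbit segment of length $L_0$ in every polygon of $\cN$ enters $O'$. Then all limit orbits of polygons in $\cN$ enter $O$ with bounded gaps. This includes all orbits and all elements of the sets $Y_W$. We may also assume that the level changes by at most $c$ in unit time throughout $\cN$.

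\begin{lem}\label{line} There are a rational $Q\in\cN$ and a closed orbit $x_1$ of $Q$, with $x_1(0)\in O$, period $h$ and level $m_0\neq0$, with the following property. Let $E$ be the compact invariant set of generalized orbits of $Q$ that avoid $O$ on some coset of $h\Z$. On every $y\in E$ the level stays within bounded distance of the line $\R m_0$.
\end{lem}
\begin{proof} Take a rational $Q_1\in\cN$ and, by Lemma \ref{close}(a), a closed orbit of $Q_1$. It enters $O$, and its level $m_0$ is nonzero because $Q_1\notin\cS$. It persists near $Q_1$, with continuously varying period, on the hypersurface where $\langle m_0,\beta\rangle$ is constant. Rational polygons are dense in this hypersurface. Choose rational $Q_2,\dots,Q_{n-1}$ on it, so that $\beta(Q_1),\dots,\beta(Q_{n-1})$ are affinely independent. Take each so close to its predecessor that Lemma \ref{barrier} applies to it from all earlier $Q_i$, with $h$ and $h'$ the periods of our orbit. Put $Q=Q_{n-1}$.

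For $y\in E$, Lemma \ref{barrier} bounds $\langle m(t),\beta(Q)-\beta(Q_i)\rangle$ for $i\leq n-2$. These $n-2$ vectors span $m_0^\perp$.
\end{proof}

Using the Euclidean distance in our coordinates, define the open cone
$$\cK=\{P\in\cN:|\langle m_0,\beta(P)-\beta(Q)\rangle|>\tfrac12|m_0|\operatorname{dist}(P,Q)\}.$$
Let $\Omega$ be the compact invariant set of limit orbits of $Q$ obtained from sequences $P_k\to Q$ in $\cK$.

\begin{lem}\label{count} There is a countable family of components $W$ of $X(Q)$, in various directions, such that every minimal subset of $\Omega\cap E$ lies in one of the $Y_W$.
\end{lem}
\begin{proof} By Corollary \ref{phases}, the elements of $E$ have only countably many directions. So it suffices to show that a minimal subset $Y$ lies in some $Y_W$. Let $y\in Y$. If $y$ eventually misses the vertices, or eventually passes all of them on the same side, then it eventually agrees with an element of some $Y_W$, and $Y\subset Y_W$. Otherwise $y$ is a chain of saddle connections that changes side infinitely often. By minimality there is then $L$ such that in every time interval of length $L$ it passes three vertices on alternating sides. We show that this contradicts \eqref{unb}.

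Let $y=\lim y_k$ with $y_k$ in $P_k\in\cK$, and put $\epsilon_k=\operatorname{dist}(P_k,Q)$. Fix a time $t$ at which $y$ is in $O$, and unfold $y$ and $y_k$ over $[t,t+L]$, starting from the face containing $y(t)$. For $Q$ the three vertices are on the line of $y$, at mutual distances bounded below. For $P_k$ they move by $O(\epsilon_k)$. The constant does not depend on $t$, because only finitely many sequences of faces occur. For large $k$ the line of $y_k$ separates the middle vertex from the other two. All three are therefore within $O(\epsilon_k)$ of that line, and so the directions satisfy $\theta_k(t)-\theta(t)=O(\epsilon_k)$.

We may assume that $y(0)\in O$. For large $k$ the levels of $y_k$ and $y$ agree at time $t$, so \eqref{dir} gives
$$\langle m(t),\beta(P_k)-\beta(Q)\rangle=O(\epsilon_k).$$
By Lemma \ref{line}, $m(t)=q(t)m_0+O(1)$ with $q(t)\in\R$. By the definition of $\cK$, $q(t)$ is bounded independently of $t$. Such times $t$ have bounded gaps, so the level of $y$ is bounded, contradicting \eqref{unb}.
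\end{proof}

\begin{lem}\label{kill} Let $W$ be a component of $X(Q)$. For a residual set of $\theta$, every generalized orbit of $Q$ in direction $\theta$ meets every $y\in Y_W$.
\end{lem}
\begin{proof} If $W$ is a cylinder, apply Corollary \ref{phases} with its circumference. Let $W$ be minimal. The property is open in $\theta$ by compactness, so we prove density.

By Lemma \ref{close}(a), any interval of directions contains a closed orbit. Let $h'$ be its period and $z\in O$ a vector on it. The flow translates of a minimal set for $\phi_{h'}$ on $Y_W$ are again minimal, and they cover $Y_W$. So one of them, $Y_0$, contains an element that is in $O$ at time $0$. By minimality there is $K$ such that each element of $Y_0$ is in $O$ at one of the times $0,h',\dots,Kh'$.

Let $O''$ be a box around $z$ whose orbits are in $O$ at all these times. By Corollary \ref{phases}, for all but countably many $\theta$ near the direction of $z$, every generalized orbit $x$ in direction $\theta$ enters $O''$ at all phases mod $h'$. Given $y\in Y_W$, choose $b$ with $\phi_by\in Y_0$, and then $s>0$ with $s\equiv b\pmod{h'}$ and $x(s)\in O''$. Then $x$ and $y$ meet at one of the times $s+kh'$, $0\leq k\leq K$.
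\end{proof}

\begin{proof}[Proof of Proposition \ref{B}] Choose a direction that satisfies Lemma \ref{kill} for all the components of Lemma \ref{count}. Let $x_2$ be an orbit in this direction with $x_2(0)\in O$.

Every $y\in\Omega$ meets $x_1$ or $x_2$. Suppose not. Since $y$ does not meet $x_1$, it avoids $O$ at the times $h,2h,\dots$. So its forward limit set lies in $\Omega\cap E$, and contains some $y'$ in one of the $Y_W$. The forward limit set of $(x_2,y)$ then contains a pair $(x,y')$, with $x$ in the direction of $x_2$, that never visits $O\times O$. This contradicts Lemma \ref{kill}.

By (F1) there are $L$, boxes $O_i\ni x_i(0)$ and a neighborhood $\mathcal V$ of $Q$ such that the following holds for $P\in\cK\cap\mathcal V$. Orbits starting in $O_1$ or $O_2$ are defined up to time $L$. Moreover, given one orbit starting in each $O_i$, every orbit defined on $[-L,L]$ meets one of the two by time $L$.

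Choose $P\in\cK\cap\mathcal V$ satisfying condition 4. Some fork passes through $O_1\times O_2$, say at time $s_0$ after the vertex. This holds for an open set of polygons and an open set of incoming directions. In each of these polygons we may therefore choose the incoming ray $\zeta:(-\infty,0)\to M$ so that it never hits a vertex. Let $t>s_0+L$ and put $y(s)=\zeta(s_0+s-t)$. For some $s\in(0,L]$, both $y(s)$ and one branch at time $s_0+s$ are in $O$. A nearby parallel orbit, passing the vertex on the side of that branch, goes from $O$ to $O$ in time $t$. Thus $N(O,O)\supset(s_0+L,\infty)$ on an open subset of $\cN$.
\end{proof}

\section{Mixing is generic}\label{end}
\begin{proof}[Proof of Theorems \ref{main} and \ref{open}] By Propositions \ref{residual}, \ref{A} and \ref{B}, the open set $\cG(O)$ is dense among the polygons for which $O$ is a box.

Let $U,V$ be boxes of a polygon satisfying condition 3. There are $s$ and a box $O\subset U$ with $\phi_sO\subset V$ for all nearby polygons, and for these $N(U,V)\supset N(O,O)+s$. So among the polygons having $U$ and $V$ as boxes, there is an open dense set on which $N(U,V)$ contains a half-line.

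There are countably many boxes, and every nonempty open set contains one. This proves Theorem \ref{main}. Given $\epsilon$, every polygon has a neighborhood and a finite family of boxes such that, for all polygons in that neighborhood, every ball of radius $\epsilon$ contains one of these boxes. Intersecting finitely many open dense sets proves Theorem \ref{open}.
\end{proof}

\end{document}
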